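\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Sine}{\mathrm{Sine}_\beta}

\begin{document}
\title{\bf Normal approximation of Gibbsian sums\\ for log and Riesz gases at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

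\begin{abstract}
We study sums of scores over one-dimensional Gibbs point processes whose repulsive pair potential is not integrable at infinity. They include the circular $\beta$-ensemble, its limit $\Sine$, and the Riesz gases with exponent $0<s<1$. At every temperature we prove variance asymptotics and a central limit theorem for measurable stabilizing scores, with a polynomial rate in the Kolmogorov distance under a mild regularity condition. For local scores there is an exact alternative: either the total score is deterministic, or it has volume order variance and is asymptotically normal. In particular, the empirical spacing distribution of the circular $\beta$-ensemble has Gaussian fluctuations for every $\beta>0$. We also treat clique counts, pair statistics and nearest neighbor graphs. No decay of correlations is assumed.
\end{abstract}

\section{Introduction and main results}

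Let $\X$ be a point configuration and let the score $\xi(x,\X)$ describe $\X$ near its point $x$. The sum
\begin{equation}\label{sum}
\sum_{x\in\X}\xi(x,\X)
\end{equation}
may count cliques, measure the length of a proximity graph, or count small spacings. For Poisson input its fluctuations are well understood \cite{PY,LSY}.

For Gibbsian input, Schreiber and Yukich \cite{SY} and Xia and Yukich \cite{XY} developed the theory for rapidly decaying potentials, in a perturbative range of intensities and temperatures. The paper \cite{XY} isolates two tasks: to show that the variance of \eqref{sum} has the order of the volume, and to bound the distance to the normal law. It also points to the long-range systems of Martin and Yalcin \cite{MY} as a setting in which such conclusions can fail.

Later work admits many more processes \cite{BYY,HOS1,HOS2,BYY2,CXY}, but it requires rapid decorrelation, and the variance lower bound is often left as a hypothesis. Rapid decorrelation is now available for larger classes of short-range gases \cite{GJ}, and for the planar Coulomb gas with $\beta\le2$ \cite{BLe}. For the log gas on the line it is false. At $\beta=2$ the truncated pair correlation decays like $|x|^{-2}$. For $\beta>2$ it is expected to oscillate with amplitude $|x|^{-4/\beta}$, which is not integrable when $\beta\ge4$; see \cite{Fo,Le}.

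This paper carries out both tasks for the long-range gases on the line, with no restriction on the temperature. First, we prove variance asymptotics and determine exactly which local scores have volume order fluctuations. Second, we prove asymptotic normality, with a polynomial rate. Third, we apply these results to spacings, to random geometric graphs and to Euclidean graphs.

\subsection{Notation and terminology}

\noindent(i) {\bf Long-range gases.} Fix $s\in[0,1)$ and $K\ge1$. For each integer $N\ge3$ let $\phi=\phi_N$ be an even $N$-periodic function, of class $C^2$ off $N\Z$, with
\begin{equation}\label{pot}
K^{-1}|x|^{-2-s}\le\phi''(x)\le K|x|^{-2-s},\qquad 0<|x|\le N/2 .
\end{equation}
The gas consists of $N$ points on the circle $\R/N\Z$ with joint density proportional to $e^{-H}$, where $H:=\sum_{i<j}\phi(x_j-x_i)$. Its periodic lift to $\R$ is a stationary point process $\cP_N$ of unit intensity.

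The temperature is absorbed in $\phi$, and $K$ is arbitrary. Thus for \emph{every} $\beta>0$ condition \eqref{pot} covers the following two models.
\begin{itemize}
\item The \emph{log gas}, or circular $\beta$-ensemble: $\phi(x)=-\beta\ln|\sin(\pi x/N)|$ and $s=0$.
\item The \emph{Riesz gas} with $0<s<1$: $\phi$ is the periodization of $\beta|x|^{-s}$, that is, $\phi''(x)=\beta s(s+1)\sum_{m\in\Z}|x+mN|^{-2-s}$.
\end{itemize}

\noindent(ii) {\bf Gaps.} Choose one of the $N$ points uniformly, call it $x_0$, and label $\cP_N$ increasingly, so that $x_{i+N}=x_i+N$. The gaps $g_i:=x_{i+1}-x_i$ form a stationary sequence of mean one. The vector $(g_1,\dots,g_N)$ has density proportional to $e^{-H}$ on the simplex $\{g_i>0,\ \sum_ig_i=N\}$. We write $\PP$, $\E$, $\|\cdot\|_p$ and $\sd$ for probability, expectation, $L^p$ norm and standard deviation under this Palm law.

Put $Y_i^k:=(g_{i-k},\dots,g_{i+k-1})$. A \emph{local function of range $k$} is a measurable $f:(0,\infty)^{2k}\to\R$, and we write $f^{(i)}:=f(Y_i^k)$. If $f$ is Lipschitz, $L(f)$ denotes the sum of the supremum norms of its $2k$ partial derivatives.

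\medskip
\noindent(iii) {\bf Infinite volume.} We say that \emph{the gas converges} if $\cP_N$ converges in law to a point process $\cP_\infty$. The log gas converges \cite{KS}, and its limit is the $\Sine$ process of \cite{VV}, scaled to unit intensity \cite{Na}. The Riesz gas converges by \cite{Bo2}. For a convergent gas we also allow $N=\infty$, and then $\PP$ is the Palm law of $\cP_\infty$.

\medskip
\noindent(iv) {\bf Stabilization.} Scores are measurable, real-valued and translation invariant. Put $\xi_i:=\xi(x_i,\cP_N)$ and, for integers $\la\le N$,
$$W_{\la,N}:=\sum_{i=1}^\la\xi_i,\qquad \sigma_N^2:=N^{-1}\Var W_{N,N}.$$
Thus $W_{N,N}$ is the sum \eqref{sum} over the whole gas. We call $\xi$ \emph{stabilizing} if there are $q>2$, $C<\infty$ and local functions $f_k$ of range $k$ such that, for all sufficiently large $N$ (including $N=\infty$ when it is allowed),
\begin{equation}\label{stab}
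\|\xi_0\|_q\le C,\qquad \|\xi_0-f_k^{(0)}\|_q\le Ck^{-4}\quad\text{for all }k\ge1 .
\end{equation}
We call $\xi$ \emph{regularly stabilizing} if, moreover, the $f_k$ can be chosen Lipschitz with $L(f_k)\le Ck^C$. This allows discontinuous scores; see Section \ref{spac}. We call $\xi$ \emph{local} if $\xi_0=f^{(0)}$ for a single local function $f$ and the first bound in \eqref{stab} holds.

By Lemma \ref{basic} below, \eqref{stab} holds whenever $\xi_0$ has a bounded moment of order greater than two and is determined inside a stopping radius whose tail decays faster than every power.

\medskip
\noindent(v) {\bf Non-degeneracy.} Let $\partial_0:=\partial/\partial g_{-1}-\partial/\partial g_0$ be the derivative with respect to the position of $x_0$. We call $\xi$ \emph{non-degenerate} if there are $k\ge1$, an open convex set $U\subset(0,\infty)^{2k}$ and a locally integrable function $h$ on $U$ with the following two properties.
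\begin{itemize}
\item $\partial_0h$ is not the zero distribution on $U$.
\item For all large $N$, the difference $W_{N,N}-h(Y_0^k)$ is unchanged when $x_0$ is moved on the circle and $Y_0^k$ stays in $U$.
\end{itemize}
In words, moving one point changes the total score in some local environment. The condition does not involve the potential or the temperature.

\subsection{Main results}

Condition \eqref{pot} is in force throughout.

\begin{theo}\label{thvar}
Let $\xi$ be stabilizing. Then $\limsup_N\sigma_N^2<\infty$ and
\begin{equation}\label{varas}
\lim_{\la\to\infty}\ \sup_{N\ge\la}\big|\la^{-1}\Var W_{\la,N}-\sigma_N^2\big|=0 .
\end{equation}
If the gas converges, then $\sigma^2(\xi):=\lim_N\sigma_N^2$ exists. If $\xi$ is non-degenerate, then $\liminf_N\sigma_N^2>0$. If $\xi$ is local and is not non-degenerate, then $W_{N,N}$ is almost surely constant for all large $N$.
\end{theo}

Let $d_K$ denote the Kolmogorov distance.

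\begin{theo}\label{thclt}
Let $\xi$ be stabilizing and non-degenerate. Then
\begin{equation}\label{clt}
\lim_{\la\to\infty}\ \sup_{N\ge\la}\ d_K\left(\frac{W_{\la,N}-\E W_{\la,N}}{\sqrt{\Var W_{\la,N}}},\,N(0,1)\right)=0 .
\end{equation}
If $\xi$ is also regularly stabilizing, then the suprema in \eqref{varas} and \eqref{clt} are $O(\la^{-a})$ for some $a>0$.
\end{theo}

The last result concerns fixed windows in the infinite system.

\begin{theo}\label{thinf}
Suppose that the gas converges and that $\xi$ is stabilizing. Then \eqref{varas} and Theorem \ref{thclt} remain true when $N=\infty$ is included, with $\sigma^2_\infty:=\sigma^2(\xi)$. Moreover, for the stationary process $\cP_\infty$, as $\la\to\infty$,
$$\la^{-1/2}\Big(\sum_{x\in\cP_\infty\cap[0,\la]}\xi(x,\cP_\infty)-\la\,\E\xi_0\Big)\ \stackrel{\mathcal D}{\longrightarrow}\ N(0,\sigma^2(\xi)).$$
\end{theo}

\noindent{\bf Remarks.} (i) (Earlier results for these gases.) Soshnikov \cite{So} proved a functional central limit theorem for the spacings of the classical compact groups, using determinantal formulas. See \cite{PDL} for functionals of determinantal processes. Pair statistics of the circular $\beta$-ensemble are studied in \cite{ASS}, where the microscopic scale is reached at $\beta=2$. For general $\beta$, central limit theorems are known for linear statistics and for particle counts \cite{Jo,Ki,Bo1}; these have variances of smaller order than the volume. Boursier \cite{Bo2} proved polynomial decay of gap correlations for the Riesz gas. We know of no earlier central limit theorem for general local sums at arbitrary $\beta$, even for the number of spacings below a given level.

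\medskip
\noindent(ii) (Fluctuations below volume order.) Natural sums with smaller fluctuations, of the kind discussed in \cite{XY}, do exist here. The total length of the Voronoi cells of $\la$ consecutive points is one. Theorem \ref{thvar} shows that, for local scores, this happens only when the total score of the finite gas is deterministic. Thus the long-range force suppresses the fluctuations of the density, but not those of any other local statistic.

\medskip
\noindent(iii) (Method.) We use the Helffer--Sj\"ostrand equation \cite{HS}. It was applied to central limit theorems by Naddaf and Spencer \cite{NS}, to log gases by Erd\H os and Yau \cite{EY}, and to Riesz gases in \cite{Bo1,Bo2}. We do not seek pointwise decay of its solutions. The main step, Lemma \ref{slow}, shows instead that a local sum has little variance in the slow modes of the Langevin dynamics. Its proof adapts Widman's hole filling \cite{Wi}, with test fields built from physical distances so that near collisions are harmless for every $\beta$. A localization formula then turns this temporal estimate into a spatial one. The final characteristic function argument is in the style of Tikhomirov \cite{Ti}. The variance lower bound is a Cram\'er--Rao inequality; for a related bound on particle counts in short-range gases see \cite{DF}.

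\medskip
\noindent(iv) (What is not proved.) The proofs use the convexity of $H$ in the ordered coordinates, so they are confined to dimension one. The exponent $a$ that they give is small. We do not obtain the presumably optimal value $1/2$.

\section{Applications}

In this section the gas is a log gas or a Riesz gas, and $\beta>0$ is arbitrary. We say that a sum over the whole gas \emph{has Gaussian volume order fluctuations} if its variance divided by $N$ tends to a positive limit and the standardized sum tends in law to $N(0,1)$. In each example Theorem \ref{thinf} gives the corresponding statement in infinite volume.

\subsection{Spacings}\label{spac}

Let $F_N(y):=N^{-1}\#\{1\le i\le N:\ g_i\le y\}$ be the empirical spacing distribution.

\begin{theo}
For $0<y_1<\dots<y_m$, the vector $\big(\sqrt N(F_N(y_j)-\E F_N(y_j))\big)_{j\le m}$ converges in law to a centered Gaussian vector with positive definite covariance. Each standardized coordinate is within $O(N^{-a})$ of $N(0,1)$ in the Kolmogorov distance, for some $a>0$.
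\end{theo}

\begin{proof}
Let $\xi_0=f(g_0)$, where $f$ is a non-trivial linear combination of the functions $\one_{(0,y_j]}$. Take $h=f(g_{-1})+f(g_0)$. Then $\partial_0h=f'(g_{-1})-f'(g_0)$ vanishes only if $f$ is affine, so $\xi$ is non-degenerate. Smoothing each jump of $f$ over a width $k^{-4q}$ shows, by Lemma \ref{dens}, that $\xi$ is regularly stabilizing. Now apply Theorems \ref{thvar} and \ref{thclt} and the Cram\'er--Wold device.
\end{proof}

\subsection{Clique counts and pair statistics}

Let $m\ge1$ and $r>0$. Let $u(z_0,\dots,z_m)$ be a bounded, measurable, translation invariant function on $\{z_0<\dots<z_m\}$. Assume that it vanishes when $z_m-z_0>r$ but does not vanish almost everywhere. Put
$$\xi_0:=\sum_{0<j_1<\dots<j_m}u(x_0,x_{j_1},\dots,x_{j_m}).$$
For $u=\one(z_m-z_0\le r)$, the total score is the number of $(m+1)$-cliques in the geometric graph of radius $r$. For $m=1$ it is a microscopic pair statistic.

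\begin{theo}
The sum $W_{N,N}$ has Gaussian volume order fluctuations.
\end{theo}

\begin{proof}
By Lemma \ref{basic}(c), the number of points in $(x_0,x_0+r]$ has tails lighter than every power, uniformly in $N$. Restricting the sum to $j_m\le k$ therefore gives \eqref{stab}.

On $U=\{g_{-m-1}>r,\ g_0>r\}$ the points $x_{-m},\dots,x_0$ are separated from all others by more than $r$, so we may take $h=u(x_{-m},\dots,x_0)$. This function does not involve $g_0$, and it vanishes when $g_{-1}>r$. Hence $\partial_0h=0$ would force $u=0$ almost everywhere.
\end{proof}

\subsection{Functionals of Euclidean graphs}

\begin{theo}
The total edge length of the $m$-nearest neighbors graph has Gaussian volume order fluctuations. So does the sum of the $b$th powers of the lengths of the Voronoi cells, for every $b>0$ with $b\ne1$.
\end{theo}

\begin{proof}
Both scores are local, with moments of all orders by Lemma \ref{basic}(a). By Theorem \ref{thvar} it suffices to check that the total is not almost surely constant. The total edge length is of order $N$ near the equally spaced configuration, and it is arbitrarily small when all points lie in a short arc. The sum of powers is continuous, and it is non-constant by the strict form of Jensen's inequality.
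\end{proof}

\section{Auxiliary results}

Until Section \ref{proofs} we take $N<\infty$. Constants $C,c$ may depend on $s$, $K$ and their subscripts, but otherwise not on $N$. Put $\gamma:=(1-s)/2$.

Labels are taken modulo $N$, and $|i-j|$ is their cyclic distance. Let $d_{ij}$ be the distance between $x_i$ and $x_j$ on the circle, and put $c_{ij}:=\phi''(x_j-x_i)$. We write $\partial_i:=\partial/\partial x_i$ and $\nabla:=(\partial_1,\dots,\partial_N)$. The Euclidean norm of $b\in\R^N$ is $|b|$. For a function $F$ of the gaps and $u\in\R^N$,
\begin{equation}\label{flux}
u\cdot\nabla F=\sum_i(u_{i+1}-u_i)\frac{\partial F}{\partial g_i},\qquad
u\cdot(\nabla^2H)u=\sum_{i<j}c_{ij}(u_i-u_j)^2 .
\end{equation}

\medskip
\noindent(i) {\bf Consequences of convexity.} By \eqref{flux} the law of the gaps is log-concave. Keeping only the neighboring pairs in the Hessian, the Brascamp--Lieb inequality \cite{BL} gives
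\begin{equation}\label{BL}
\Var F\le K\,\E\sum_ig_i^{2+s}\Big(\frac{\partial F}{\partial g_i}\Big)^2 .
\end{equation}
For an integer $\ell\ge1$, call the label $i$ \emph{$\ell$-regular} if $g_{i-1}^{-s}\le\ell^\gamma$, $g_i^{-s}\le\ell^\gamma$, and
$$|x_{i+m}-x_i-m|\le|m|/2\qquad\text{whenever }\ell^\gamma\le|m|\le N/2 .$$

\begin{lemm}\label{basic}
The following hold for every $p\ge1$.
\begin{enumerate}
\item[(a)] $\|g_i\|_p+\|g_i^{-s}\|_p\le C_p$, and $\PP[g_i\le y]\le Cy$ for $y>0$.
\item[(b)] If $|\partial F/\partial g_i|\le b_i$ for $1\le i\le N$, then $\|F-\E F\|_p\le C_p|b|$. In particular, $\|x_{i+m}-x_i-m\|_p\le C_p|m|^{1/2}$ for $|m|\le N$.
\item[(c)] For $i\ne j$ we have $\PP[d_{ij}<|i-j|/2]\le C_p|i-j|^{-p}$ and $\|c_{ij}(d_{ij}\wedge1)^2\|_p\le C_p|i-j|^{-2}$. For $r\ge1$ we have $\|\#\{j:d_{ij}\le r\}\|_p\le C_pr$.
\item[(d)] $\PP[i\text{ is not $\ell$-regular}]\le C_p\ell^{-p}$.
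\end{enumerate}
\end{lemm}

\begin{proof}
(a) A positive log-concave variable of mean one has all moments bounded by universal constants. Let $e^{-\psi}$ be the density of $g_1$. By Pr\'ekopa's theorem, $\psi-\phi$ is convex. We have $\psi'(1/2)\le2$, since otherwise $\E[g_1\mid g_1>1/2]<1$ and so $\E g_1<1$. By \eqref{pot} there is therefore a constant $y_0>0$ with $\psi'(y)\le-cy^{-1-s}$ on $(0,y_0]$. So the density is increasing there, it is at most $2/y_0$ at $y_0/2$, and it is at most $C\exp(-c\int_y^{y_0/2}z^{-1-s}dz)$ for $y\le y_0/2$. This proves (a).

(b) Let $\E F=0$. For $p=2$ use \eqref{BL}. For $p\ge4$, apply \eqref{BL} to $|F|^{p/2}$ and use (a) and H\"older's inequality to get
$$\|F\|_p^p\le\|F\|_{p/2}^p+C_p|b|^2\|F\|_p^{p-2}.$$
Now use induction along the powers of two.

(c), (d) If $1\le m\le N/2$ and $|x_{i+m}-x_i-m|\le m/2$, then $m/2\le d_{i,i+m}\le3m/2$. By (b), this inequality fails with probability at most $C_pm^{-p}$ for every $p$. We also always have $c_{ij}(d_{ij}\wedge1)^2\le K(1+g_{i-1}^{-s}+g_i^{-s})$. The claims follow from (a) and the inequalities of Markov, H\"older and Minkowski.
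\end{proof}

Put $\omega(y):=\min(y,1/y)^\gamma$. There is a constant $\ell_0$ such that, if $i$ is $\ell$-regular and $\ell_0\le\ell\le r\le N$, then
\begin{gather}
g_i\le\ell,\qquad \#\{j:d_{ij}\le r\}\ge r/2,\qquad \#\{j:d_{ij}\le3r\}\le Cr,\label{count}\\
\sum_{j\ne i}\frac{c_{ij}\,\big((d_{ij}/r)\wedge1\big)^2}{\omega\big((d_{ij}\vee\ell)/r\big)}\le Cr^{-1-s}.\label{cond}
\end{gather}
The bounds \eqref{count} are immediate. For \eqref{cond}, consider first the labels with $|i-j|<\ell^\gamma$. They have $d_{ij}\le\ell$ and $c_{ij}d_{ij}^2\le K\ell^\gamma$, so they contribute at most $2K\ell^{2\gamma}r^{-2}(r/\ell)^\gamma\le2Kr^{-1-s}$. For the other labels $d_{ij}$ is comparable to $m=|i-j|$. They contribute at most
$$Cr^{\gamma-2}\sum_{m\le r}m^{-s-\gamma}+Cr^{-\gamma}\sum_{m>r}m^{\gamma-2-s}\le Cr^{-1-s}.$$

We also record the Palm inversion formula:
\begin{equation}\label{palm}
\cP_N\text{ has the law of }\{x_i-x_0-Vg_0:\ i\in\Z\}\text{ under }g_0\,d\PP,
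\end{equation}
where $V$ is independent and uniform on $[0,1]$. By Lemma \ref{basic} the gap sequences are tight and uniformly integrable. Their subsequential limits have positive entries and divergent sums, and \eqref{palm} passes to the limit. So if the gas converges, the gap sequence converges in law to the Palm gap sequence of $\cP_\infty$.

\medskip
\noindent(ii) {\bf Forces and local densities.}

\begin{lemm}\label{force}
There are random variables $\Xi_i\ge0$, with $\|\Xi_i\|_p\le C_p$ for every $p$, which have the following property. Let $J$ be a set of $M$ consecutive labels containing $i$. Suppose that $|x-x_i|\le R$, and that $x$ is at distance at least $\varrho\in(0,1]$ from all points with labels outside $J$. Then
$$\Big|\sum_{j\notin J}\phi'(x-x_j)\Big|\le C\varrho^{-1-s}(M+R+\Xi_i).$$
\end{lemm}

\begin{proof}
Put $\Delta_m:=|x_{i+m}-x_i-m|+|x_i-x_{i-m}-m|$ and
$$\Xi_i:=\sum_{1\le m<N/2}\big(m^{-2}\Delta_m+\one(\Delta_m>m/2)\big).$$
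The moment bound follows from Lemma \ref{basic}(b).

Since $\phi'(N/2)=0$, each term of the force is at most $C\varrho^{-1-s}$ in absolute value. For $M+4R<m<N/2$, pair the labels $i+m$ and $i-m$, both of which lie outside $J$. At most $2(M+4R)+1$ terms stay unpaired. A pair contributes $\phi'(x-x_{i-m})-\phi'(x_{i+m}-x)$. If $\Delta_m\le m/2$, then both arguments lie in $[m/4,N-m/4]$, and the pair contributes at most $Cm^{-2}(\Delta_m+2R)$. Summing over $m$ proves the lemma.
\end{proof}

\begin{lemm}\label{dens}
Let $k\ge1$ and let $A\subset(0,\infty)^k$ be compact. For all large $N$, the density $p_N$ of $k$ consecutive gaps is bounded above, bounded away from zero, and Lipschitz on $A$, uniformly in $N$.
\end{lemm}

\begin{proof}
Choose $M>k$ so large that $y_1+\dots+y_k<M/4$ on $A$ and $\PP[M/2\le x_{M+1}-x_0\le2M]\ge3/4$ for all large $N$. Condition on the points with labels outside $J:=\{1,\dots,M\}$, and put $\Psi(x):=\sum_{j\notin J}\phi(x-x_j)$.

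By Lemma \ref{force}, with probability at least $1/2$ the conditioning has two properties. The interval $(x_0,x_{M+1})$ has length between $M/2$ and $2M$. Also $|\Psi'(x)|\le C_M\varrho^{-1-s}$ whenever $x$ lies in this interval at distance at least $\varrho\in(0,1]$ from its ends.

The conditional density of $x_1,\dots,x_M$ is proportional to
$$\exp\Big(-\sum_{1\le i<j\le M}\phi(x_j-x_i)-\sum_{i=1}^M\Psi(x_i)\Big).$$
Subtract constants so that $\phi(1)=0$ and $\Psi$ vanishes at the midpoint of the interval. On the event above, the exponent is at most $C_M$ by convexity. It is at least $-C_{M,\varrho}$ when $g_0,\dots,g_M\ge\varrho$. Integrating out all gaps other than $g_0,\dots,g_{k-1}$ gives $p_N\ge c_A$ on $A$.

Apply this bound on a compact neighborhood of $A$. Since $\ln p_N$ is concave and $\int p_N=1$, the upper bound follows on a smaller neighborhood. A bounded concave function is Lipschitz on interior compact sets, which completes the proof.
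\end{proof}

\medskip
\noindent(iii) {\bf Removing the singularity.} Fix $N$ and normalize $\phi(N/2)=0$. For $0<\tau<1$, let $\phi_\tau:\R\to[0,\infty)$ agree with $\phi$ on $[\tau,N-\tau]$ and be continued on both sides by its second order Taylor polynomial. Put $H_\tau:=\sum_{1\le i<j\le N}\phi_\tau(x_j-x_i)$. Let $\PP^\tau$ be the law with density proportional to $e^{-H_\tau}$ on $\R^N$ modulo common translations. The gaps still sum to $N$ and are still stationary, but they may now be negative.

Under $\PP^\tau$ we use three conventions. We put $c_{ij}:=\phi_\tau''(x_j-x_i)$ for $1\le i<j\le N$. We extend Lipschitz functions of the gaps by taking the positive part of each gap. We call a label $\ell$-regular only if, in addition, all gaps exceed $\tau$. Then \eqref{count} and \eqref{cond} remain true, and
\begin{equation}\label{clow}
c_{ij}\ge K^{-1}(d_{ij}\vee1)^{-2-s}.
\end{equation}

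For $x\le\tau$ we have $\phi_\tau(x)\ge\phi(\tau)+(2K)^{-1}\tau^{-2-s}(\tau-x)^2$. On $(0,N/2]$ we have $x^{-s}\le C_N(1+\phi(x))$. Hence
$$c_{ij}d_{ij}^2+\sum_mg_m^2\le C_N(1+H_\tau).$$
As $\tau\downarrow0$, $H_\tau$ tends to $H$ on the open simplex and to infinity off its closure. Dominated convergence now gives the following principle.
\begin{itemize}
\item[(T)] Let $Z_\tau$ be bounded by a fixed polynomial in $H_\tau$, and let $Z_\tau=Z$ when all gaps exceed $\tau$. Then $\E^\tau Z_\tau\to\E Z$.
\end{itemize}
We shall need Lemma \ref{basic}(c), Lemma \ref{basic}(d) for $\ell\le N$, and the bound on $\|g_i\|_p$, and only for $p$ up to a fixed constant. By (T), these hold under $\PP^\tau$ with larger constants, still independent of $N$, as soon as $\tau\le\tau_N$. From now on $\tau\le\tau_N$, and we omit the index $\tau$ when working under $\PP^\tau$.

\medskip
\noindent(iv) {\bf The Helffer--Sj\"ostrand equation.} We work under $\PP^\tau$. All functions, and all vector fields $u=(u_1,\dots,u_N)$, depend only on the gaps. Put $\langle u,w\rangle:=\E\,u\cdot w$ and $\|u\|^2:=\langle u,u\rangle$. Define
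$$\delta(u):=\sum_i(u_i\partial_iH-\partial_iu_i),\qquad
\cE(u,w):=\E\sum_i\nabla u_i\cdot\nabla w_i+\E\sum_{i<j}c_{ij}(u_i-u_j)(w_i-w_j),$$
and write $\cE(u):=\cE(u,u)$. For functions and fields in the Sobolev space $H^1(\PP^\tau)$, integration by parts gives
\begin{equation}\label{boch}
\E[G\,\delta(w)]=\langle\nabla G,w\rangle,\qquad
\E[\delta(u)\delta(w)]=\E\sum_{i,j}\partial_iu_j\,\partial_jw_i+\E\,u\cdot(\nabla^2H)w .
\end{equation}
In particular $\E\,\delta(w)^2\le\cE(w)$.

Let $\cL:=\delta\circ\nabla$ be the non-negative self-adjoint Langevin operator. Since $H_\tau$ is convex with bounded Hessian, the domain of $\cL$ is $H^2(\PP^\tau)$; see \cite{DL}. By \eqref{clow} all $c_{ij}$ are at least $K^{-1}N^{-3}$. So the Hessian is at least $K^{-1}N^{-2}$ on vectors of sum zero, and $\cL$ has a spectral gap of at least $K^{-1}N^{-2}$.

Let $F$ be Lipschitz and $\eps\ge0$. Put $\psi^\eps:=(\eps+\cL)^{-1}(F-\E F)$ and $u^\eps:=\nabla\psi^\eps$. The matrix $(\partial_iu_j^\eps)$ is symmetric, so \eqref{boch} gives the equation of \cite{HS}:
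\begin{equation}\label{HS}
\cE(u^\eps,w)+\eps\langle u^\eps,w\rangle=\langle\nabla F,w\rangle\qquad\text{for all }w\in H^1 .
\end{equation}
For $\eps>0$ put $M:=\eps^{-1}\max_j\|\partial_jF\|_\infty$. Testing \eqref{HS} with $w_i=(u_i^\eps-M)_+$, and doing the same for $-F$, gives
\begin{equation}\label{maxp}
|u_i^\eps|\le\eps^{-1}\max_j\|\partial_jF\|_\infty .
\end{equation}
Finally, define
\begin{equation}\label{Bdef}
B_\eps(F):=\eps\Cov(F,\psi^\eps)=\Var F-\langle\nabla F,u^\eps\rangle=\|\eps\psi^\eps\|_2^2+\eps\|u^\eps\|^2 .
\end{equation}
This is the integral of $\eps/(\eps+y)$ against the spectral measure of $F-\E F$. It measures the variance carried by the modes that relax more slowly than $\eps$.

\section{Variance and moment bounds}

\begin{lemm}\label{slow}
There is $\alpha=\alpha(s,K)\in(0,1/4]$ with the following property. Let $f$ be a Lipschitz local function, $b\in\R^N$, and $F:=\sum_{i=1}^Nb_if^{(i)}$. Then, under $\PP^\tau$,
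$$B_\eps(F)\le C\,L(f)^2\,|b|^2\,\eps^{2\alpha},\qquad 0<\eps\le1 .$$
\end{lemm}

\begin{proof}
\emph{Step 1: reductions.} We may assume $L(f)=1$. By stationarity, $b\mapsto B_\eps(F)$ is a non-negative circulant quadratic form. Its eigenvectors are sines and cosines. It therefore suffices to prove
\begin{equation}\label{red}
B_\eps(F)\le CN\eps^{2\alpha}\qquad\text{when }|b_i|\le1\text{ for all }i .
\end{equation}
In this case $|\partial F/\partial g_i|\le1$. By \eqref{flux} and \eqref{clow}, every field $u$ satisfies
\begin{equation}\label{src}
|\langle\nabla F,u\rangle|\le\E\sum_i|u_{i+1}-u_i|\le CN^{1/2}\cE(u)^{1/2}.
\end{equation}
With \eqref{HS} this gives $\cE(u^\eps)+\eps\|u^\eps\|^2\le CN$ for all $\eps\ge0$. Taking $\eps=0$ gives $\Var F\le CN$.

So \eqref{red} is trivial when $\eps$ is bounded below. For $\eps\le N^{-4}$, the spectral gap gives $B_\eps(F)\le K\eps N^2\Var F\le CN\eps^{1/2}$. By dyadic telescoping, it remains to prove that
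\begin{equation}\label{goal}
B_{2\eps}(F)-B_\eps(F)\le CN\eps^{2\alpha},\qquad N^{-4}/2\le\eps\le\eps_0,
\end{equation}
where $\eps_0$ is a small constant.

Put $v:=u^\eps-u^{2\eps}$ and $z:=2u^{2\eps}-u^\eps$. The left side of \eqref{goal} equals $\langle\nabla F,v\rangle$, and
\begin{equation}\label{veq}
\cE(v,w)=\eps\langle z,w\rangle\ \text{ for all }w\in H^1,\qquad \cE(v)+\eps\|z\|^2\le CN,\qquad |v_i|\le3/\eps .
\end{equation}

Let $\ell:=\lceil\eps^{-1/10}\rceil$. If $\eps_0$ is small, then $\ell\ge\ell_0$ and $\ell^2\le N$. Call a pair of labels \emph{regular} if both labels are $\ell$-regular. Put $e_{ij}:=c_{ij}(v_i-v_j)^2$. Record the energy of the regular pairs by length in the measure
$$\fe(A):=N^{-1}\,\E\sum_{i<j\text{ regular}}e_{ij}\,\one(d_{ij}\vee\ell\in A),\qquad A\subset[\ell,\infty).$$
Its total mass is at most $C$. We shall show that its atom at $\ell$ is small.

\medskip
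\emph{Step 2: a Caccioppoli inequality.} Fix $r\in[\ell,\ell^2]$. We claim that
\begin{equation}\label{cacc}
\fe([\ell,r])\le C_1\,\Omega+Cr^{-\gamma},\qquad\text{where }\Omega:=\int\omega(y/r)\,\fe(dy)\le C .
\end{equation}
Let $\theta_{ij}:=\min\{1,(2-d_{ij}/r)_+\}$, and define
\begin{align*}
w_i&:=\frac1r\sum_j\theta_{ij}(v_i-v_j), & D_i&:=\frac1r\sum_j\theta_{ij},\\
o_i&:=\frac1r\sum_{j:\,d_{ij}\le3r}|v_i-v_j|, & q_i&:=\frac1r\sum_{j:\,d_{ij}\le3r}(v_i-v_j)^2 .
\end{align*}
We shall test \eqref{veq} with $w$. Note that $|w_i|\le o_i$.

We first bound $o_i$ and $q_i$. If $i$ is regular, then $o_i^2\le Cq_i$ by \eqref{count}. If $d_{ij}\le3r$, then \eqref{clow} gives
$$(v_i-v_j)^2\le Cr^{2+s}\,\omega\big((d_{ij}\vee\ell)/r\big)\,e_{ij}.$$
For the terms involving an irregular label we use $|v_i|\le3/\eps$, Lemma \ref{basic}(c),(d) and H\"older's inequality. An irregular label has probability at most any prescribed power of $\eps$, up to a constant, so these terms total at most $CN\eps^2$. Hence
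\begin{equation}\label{osc}
\E\sum_i(o_i^2+q_i)\le CN\big(r^{1+s}\Omega+\eps^2\big)\le CNr^{1+s}.
\end{equation}
In particular, the right side of the equation in \eqref{veq} satisfies
\begin{equation}\label{rhs}
\eps|\langle z,w\rangle|\le CN\eps^{1/2}r\le CNr^{-1}.
\end{equation}

Next consider the gradient part of $\cE(v,w)$. By the symmetry of $\theta_{ij}$,
$$\sum_i\nabla v_i\cdot\nabla w_i=\frac1{2r}\sum_{i,j}\theta_{ij}|\nabla v_i-\nabla v_j|^2+\sum_i\nabla v_i\cdot\frac1r\sum_j(v_i-v_j)\nabla\theta_{ij}.$$
The first term is non-negative. The function $\theta_{ij}$ depends only on $x_j-x_i$, is $r^{-1}$-Lipschitz, and vanishes for $d_{ij}\ge2r$. So the last vector has squared norm at most $r^{-2}o_i^2+r^{-3}q_i$. By \eqref{veq} and \eqref{osc},
\begin{equation}\label{gradpart}
\E\sum_i\nabla v_i\cdot\nabla w_i\ge-CNr^{(s-1)/2}=-CNr^{-\gamma}.
\end{equation}

For the remaining part of $\cE(v,w)$, use the identity
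$$w_i-w_j=D_i(v_i-v_j)+\frac1r\sum_m(\theta_{im}-\theta_{jm})(v_j-v_m).$$
If $d_{ij}\le r$, the last term is at most $(d_{ij}/r)\,o_j$ in absolute value. If $d_{ij}>r$, we use $|w_i-w_j|\le o_i+o_j$ instead. With $\pi_{ij}:=(d_{ij}/r)\wedge1$, in both cases
\begin{equation}\label{pair}
c_{ij}(v_i-v_j)(w_i-w_j)\ge D_i\,e_{ij}\one(d_{ij}\le r)-c_{ij}\pi_{ij}|v_i-v_j|(o_i+o_j).
\end{equation}
We have $D_i\ge0$ always, and $D_i\ge1/2$ for regular $i$. So the first terms on the right of \eqref{pair} have total expectation at least $\frac12N\fe([\ell,r])$.

For a regular pair put $\omega_{ij}:=\omega((d_{ij}\vee\ell)/r)$. The last term of \eqref{pair} is at most
$$\omega_{ij}e_{ij}+c_{ij}\pi_{ij}^2\,\omega_{ij}^{-1}(o_i^2+o_j^2).$$
By \eqref{cond} and \eqref{osc}, these terms have total expectation at most $CN(\Omega+\eps^2)$.

For the other pairs, the Cauchy--Schwarz inequality bounds the total expectation of the last terms of \eqref{pair} by
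$$\cE(v)^{1/2}\Big(\E\sum_{i<j\text{ not regular}}c_{ij}(d_{ij}\wedge1)^2(o_i+o_j)^2\Big)^{1/2}\le CN\eps .$$
Here we used $\|o_i\|_p\le C_p/\eps$, Lemma \ref{basic}(c),(d) and H\"older's inequality. Combining these bounds with \eqref{veq}, \eqref{rhs} and \eqref{gradpart} proves \eqref{cacc}.

\medskip
\emph{Step 3: hole filling.} Let $0<\kappa\le\gamma/2$ and put $A:=\int(\ell/y)^\kappa\,\fe(dy)$. Multiply \eqref{cacc} by $\kappa(\ell/r)^\kappa r^{-1}$ and integrate over $r\in[\ell,\ell^2]$. The left side becomes
$$\int\big((\ell/y)^\kappa-\ell^{-\kappa}\big)_+\,\fe(dy)\ge A-C\ell^{-\kappa}.$$
Since $\int_0^\infty\omega(x)x^{\kappa-1}dx\le3/\gamma$, the right side is at most $3C_1\kappa\gamma^{-1}A+C\ell^{-\gamma}$. Choose $\kappa$ so that $3C_1\kappa/\gamma\le1/2$. Then
$$\fe(\{\ell\})\le A\le C\ell^{-\kappa}.$$

A regular pair $(i,i+1)$ has $d_{i,i+1}\le\ell$ by \eqref{count}. We apply the first inequality of \eqref{src} to $v$, and then the Cauchy--Schwarz inequality to the regular pairs. This gives
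$$\langle\nabla F,v\rangle\le CN\,\fe(\{\ell\})^{1/2}+CN\eps\le CN\eps^{\kappa/20}.$$
This is \eqref{goal} with $\alpha=\kappa/40$.
\end{proof}

The next lemma takes the place of a mixing condition.

\begin{lemm}\label{decouple}
Let $N\ge16n$, let $f$ be a Lipschitz local function of range at most $n$, and let $S:=\sum_{i\in I}f^{(i)}$ with $I\subset\{-n,\dots,n\}$. Let $G$ be a Lipschitz function of the gaps $g_j$, $8n\le j<N-8n$, and put $\Lambda:=\max_j\|\partial G/\partial g_j\|_\infty$. Then, under $\PP$,
$$|\Cov(S,G)|\le C\,L(f)\,(\#I)^{1/2}\,n^{-\alpha}\big(\sd G+\Lambda\big).$$
\end{lemm}

\begin{proof}
We may assume $L(f)=1$ and $I\neq\emptyset$. By Lemma \ref{basic}(b) we may also assume $n\ge\ell_0$. By (T) it suffices to prove the bound under $\PP^\tau$.

Take $F=S$ and $\eps:=n^{-1-s}$ in \eqref{HS}, and write $\psi,u$ for $\psi^\eps,u^\eps$. By \eqref{Bdef}, Lemma \ref{slow} and \eqref{maxp},
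\begin{equation}\label{small}
\|\eps\psi\|_2^2+\eps\|u\|^2\le C(\#I)\,n^{-2\alpha},\qquad |u_i|\le2n^2 .
\end{equation}
Put $\eta_i:=\min\{1,(d_{0i}/n-3)_+\}$, and let $\eta u$ denote the field $(\eta_iu_i)$. Since $S-\E S=\eps\psi+\delta(u)$,
\begin{equation}\label{three}
\Cov(S,G)=\Cov(\eps\psi,G)+\Cov(\delta(\eta u),G)+\langle(1-\eta)u,\nabla G\rangle .
\end{equation}

Let $\cG$ be the event that all labels $j$ with $|j|\le16n$ are $n$-regular. Its complement has probability at most any prescribed power of $1/n$, up to a constant. On $\cG$ we have $\eta_j=0$ for $|j|\le2n$ and $\eta_j=1$ for $|j|\ge8n$. Thus on $\cG$ both $(1-\eta)u\cdot\nabla G$ and $\eta^2u\cdot\nabla S$ vanish. By \eqref{small} and Lemma \ref{basic}(c), the last term of \eqref{three} is at most $C\Lambda/n$ in absolute value, and $|\langle\nabla S,\eta^2u\rangle|\le Cn^{-2}$.

It remains to bound $\cE(\eta u)$. Expanding the squares gives the localization formula
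$$\cE(\eta u)=\cE(u,\eta^2u)+\E\sum_i|\nabla\eta_i|^2u_i^2+\E\sum_{i<j}c_{ij}(\eta_i-\eta_j)^2u_iu_j .$$
By \eqref{HS}, the first term is at most $\langle\nabla S,\eta^2u\rangle\le Cn^{-2}$. The second is at most $2n^{-2}\|u\|^2\le2\eps\|u\|^2$. The third is at most $\E\sum_i\kappa_iu_i^2$, where $\kappa_i:=\sum_jc_{ij}(\eta_i-\eta_j)^2$.

On $\cG$ we have $\kappa_i\le Cn^{-1-s}=C\eps$ for every $i$. For $|i|\le16n$ this follows from \eqref{cond} with $\ell=r=n$. For $|i|>16n$, only the labels $|j|<8n$ contribute, and each of them has $d_{ij}\ge4n$. Off $\cG$ we use
$$\sum_i\kappa_i\le2\sum_j\one(d_{0j}\le4n)\sum_ic_{ij}(d_{ij}\wedge1)^2 .$$
The right side has $L^2$ norm at most $Cn$ by Lemma \ref{basic}(c). So the contribution of $\cG^c$ is at most $Cn^{-2}$. Altogether,
$$\E\,\delta(\eta u)^2\le\cE(\eta u)\le C\eps\|u\|^2+Cn^{-2}.$$
Now apply \eqref{small} and the Cauchy--Schwarz inequality to the first two terms of \eqref{three}.
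\end{proof}

The following bound allows us to pass from Lipschitz scores to measurable ones.

\begin{lemm}\label{meas}
Let $p>2$. For every local function $f$ of range $k$ and every $b\in\R^N$,
$$\sd\Big(\sum_{i=1}^Nb_if^{(i)}\Big)\le C_p\,k^3\,|b|\,\|f^{(0)}\|_p .$$
\end{lemm}

\begin{proof}
Put $m:=2k$ and $F:=\sum_ib_if^{(i)}$. The trivial bound $\sd F\le N^{1/2}|b|\,\|f^{(0)}\|_2$ settles the case $m>N/8$. If $m\le N/8$, the same bound, H\"older's inequality and Lemma \ref{basic}(b) dispose of the part of $f$ on which its arguments sum to at least $N/4$. By density we may therefore assume that $f$ is smooth, with compact support in $\{y\in(0,\infty)^m:\ \sum_ly_l<N/4\}$.

Work under $\PP^\tau$ and let $u:=u^0$. By \eqref{HS} and \eqref{Bdef}, $\Var F=\langle\nabla F,u\rangle=\cE(u)$. Put
$$\cE_l:=\E\big[c_{l,l+1}(u_{l+1}-u_l)^2+|\nabla(u_{l+1}-u_l)|^2\big],\qquad\text{so that }\sum_l\cE_l\le4\Var F .$$
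After a shift of labels, each term of $\langle\nabla F,u\rangle$ is some $b_i$ times $\E[w\,\partial f/\partial g_l]$. Here $f=f(g_1,\dots,g_m)$, $1\le l\le m$ and $w:=u_{l+1}-u_l$.

We remove the derivative from $f$ by lengthening $g_l$ at the expense of the first large gap after $g_m$. Let $\chi$ be the piecewise linear function equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Put
$$\chi_j:=\chi(g_j)\prod_{m<i<j}(1-\chi(g_i)),\qquad e:=\sum_{j=m+1}^N\chi_j\,\one_{\{l+1,\dots,j\}} .$$
On the support of $f$, some gap $g_j$ with $m<j\le N$ exceeds $3/4$. Hence $\sum_j\chi_j=1$ there, and $e\cdot\nabla f=\partial f/\partial g_l$. By \eqref{boch},
$$\big|\E[w\,\partial f/\partial g_l]\big|=\big|\E[f\,(w\,\delta(e)-e\cdot\nabla w)]\big|\le\Gamma\,\cE_l^{1/2},$$
where
$$\Gamma:=\max_{l\le m}\Big(\big\|f\,c_{l,l+1}^{-1/2}\,\delta(e)\big\|_2+\big\|f\,|e|\big\|_2\Big).$$
Summing over the terms gives $\Var F\le m\,\Gamma\,|b|\,(4\Var F)^{1/2}$, that is, $\sd F\le2m\,\Gamma\,|b|$.

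We now let $\tau\downarrow0$. The forces inside a block of labels cancel, so
$$\delta(e)=\sum_j\chi_j\sum_{i=l+1}^j\ \sum_{i'\notin\{l+1,\dots,j\}}\phi'(x_i-x_{i'})+\sum_j\frac{\partial\chi_j}{\partial g_j}.$$
Under $\PP^\tau$ the force $\phi'$ is replaced by its regularized version. Where $f\chi_j\ne0$, both $g_l$ and $g_j$ exceed a constant $\varrho_0>0$ that depends on $f$. If no gap is below $-\varrho_0/(2N)$, the forces in the display are bounded uniformly in $\tau$. Otherwise $\tau^{-2}\le C_{N,f}H_\tau$, and the forces are bounded by a polynomial in $H_\tau$. So (T) applies, and it remains to show that $\Gamma\le C_pk^2\|f\|_p$ under $\PP$.

Let $J$ be the first $j>m$ with $g_j\ge1/2$, and put $J:=N$ if there is none up to $N$. By Lemma \ref{basic}(b), $\PP[J>m+i]\le C_{p'}i^{-p'}$ for every $p'$. Since $\chi_j=0$ for $j>J$, we have $|e|^2\le J$. Lemma \ref{force}, with $R=0$ and $\varrho:=g_l\wedge\frac14$, gives
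$$|\delta(e)|\le C\varrho^{-1-s}\sum_{i\le J}(J+\Xi_i).$$
Moreover $c_{l,l+1}^{-1/2}\varrho^{-1-s}\le C(g_l^{-s/2}+g_l^2)$. By Lemma \ref{basic}(a), both $c_{l,l+1}^{-1/2}\delta(e)$ and $|e|$ have $L^{p'}$ norm at most $C_{p'}k^2$ for every $p'$. H\"older's inequality completes the proof.
\end{proof}

\begin{lemm}\label{lower}
If $\xi$ is stabilizing and non-degenerate, then $\liminf_N\sigma_N^2>0$.
\end{lemm}

\begin{proof}
Let $k$, $U$ and $h$ be as in the definition of non-degeneracy. Choose $\zeta\in C_c^\infty(U)$ with $\theta:=-\int h\,\partial_0\zeta\ne0$. Let $p_N$ be the density of $Y_0^k$, and put $v_i:=(\zeta/p_N)(Y_i^k)$. By Lemma \ref{dens}, $\zeta/p_N$ is bounded and Lipschitz, uniformly in large $N$.

The component $v_i$ vanishes unless $x_i$ is at a distance at least $c_\zeta>0$ from its neighbors. So the integrations by parts in \eqref{boch} are valid for $v$ under $\PP$, without boundary terms. By Lemma \ref{basic}(c),
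$$\E\,\delta(v)^2\le\cE(v)\le C_\zeta N+2\,\E\sum_iv_i^2\sum_{j\ne i}c_{ij}\le C_\zeta'N .$$

Put $\delta_0:=v_0\,\partial_0H-\partial_0v_0$, and integrate first over $x_0$ with the other points fixed. The definition of non-degeneracy gives $\E[W_{N,N}\,\delta_0]=\E[h(Y_0^k)\,\delta_0]$. For smooth $h$ this equals $\E[v_0\,\partial_0h]=\int\zeta\,\partial_0h=\theta$. Since $\delta_0$ is bounded for fixed $N$, the same value is obtained for locally integrable $h$ by approximation. By stationarity, $\Cov(W_{N,N},\delta(v))=N\theta$. The Cauchy--Schwarz inequality yields $\sigma_N^2\ge\theta^2/C_\zeta'$.
\end{proof}

\section{Proofs of Theorems \ref{thvar}--\ref{thinf}}\label{proofs}

For a local function $f$ or a score $\xi$, let $W^f_\la$ or $W^\xi_\la$ denote the centered sum over the labels $1,\dots,\la$. Put
$$v_N^f(\la):=\la^{-1}\Var W_\la^f,\qquad \varphi^f(t):=\E\exp\big(\mathrm it\la^{-1/2}W^f_\la\big),$$
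and define $v_N^\xi$ and $\varphi^\xi$ in the same way.

\begin{lemm}\label{lip}
Let $\la\le N<\infty$, let $f$ be a Lipschitz local function of range at most $\la^{1/2}$, and put $L:=\max(1,L(f))$. Then
\begin{align}
\big|v_N^f(\la)-v_N^f(N)\big|&\le CL^2\la^{-\alpha/4},\label{lipv}\\
\big|\varphi^f(t)-e^{-v_N^f(\la)t^2/2}\big|&\le CL^3|t|(1+t^2)\la^{-\alpha/4},\qquad t\in\R .\label{lipc}
\end{align}
\end{lemm}

\begin{proof}
We drop the superscript $f$ and write $W:=W_\la$. By Lemma \ref{basic}(b) we may assume that $\la$ is large. Put $n:=\lfloor\la^{1-\alpha}\rfloor$, so that
$$(\la/n)^{1/2}n^{-\alpha}+(n/\la)^{1/2}\le C\la^{-\alpha/4}.$$
Split $\{1,\dots,\la\}$ into consecutive blocks of length $n$, the last one possibly shorter. Let $S_b$ be the centered sum over the $b$th block. Let $T_b$ be the centered sum over those labels in $\{1,\dots,\la\}$ whose cyclic distance from the first label of that block is less than $10n$. By Lemma \ref{basic}(b),
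$$\|S_b\|_4+\|T_b\|_4\le CLn^{1/2},\qquad \|W-T_b\|_2\le CL\la^{1/2}.$$
Lemma \ref{decouple} applies to $S_b$ and any smooth function of $W-T_b$ with bounded derivative.

Put $Z:=\la^{-1}\sum_bS_bT_b$. Taking $G=W-T_b$ in Lemma \ref{decouple} gives
\begin{equation}\label{EZ}
|v_N(\la)-\E Z|\le CL^2(\la/n)^{1/2}n^{-\alpha}.
\end{equation}
For all but a bounded number of blocks, $\E S_bT_b$ equals a number $n\mu$ that depends only on $f$, $n$ and $N$. Hence $|v_N(\la)-\mu|\le CL^2\la^{-\alpha/4}$. The same argument, with the same $n$ and $\mu$, applies to every $\la'\in[\la,2\la]$ with $\la'\le N$. So $|v_N(\la)-v_N(\la')|\le CL^2\la^{-\alpha/4}$, and summing over dyadic scales proves \eqref{lipv}.

Each gap enters a bounded number of the products $S_bT_b$, and at most $C\la$ gaps enter any of them. By \eqref{BL},
\begin{equation}\label{VZ}
\Var Z\le CL^4n/\la .
\end{equation}
Put $t':=t\la^{-1/2}$. Then $\varphi'(t)=\mathrm i\la^{-1/2}\sum_b\E[S_be^{\mathrm it'W}]$, and
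$$e^{\mathrm it'W}=e^{\mathrm it'(W-T_b)}+\mathrm it'T_b\,e^{\mathrm it'W}+O(t'^2T_b^2).$$
By Lemma \ref{decouple}, the first term contributes at most $CL^2(1+|t|)(\la/n)^{1/2}n^{-\alpha}$ to $\varphi'(t)$. The third contributes at most $CL^3t^2(n/\la)^{1/2}$. The second contributes $-t\,\E[Ze^{\mathrm it'W}]$. With \eqref{EZ} and \eqref{VZ} we obtain
$$|\varphi'(t)+v_N(\la)\,t\,\varphi(t)|\le CL^3(1+t^2)\la^{-\alpha/4}.$$
Integrating this differential inequality gives \eqref{lipc}.
\end{proof}

We next approximate a stabilizing score. From here on constants may depend on $\xi$, and $N$ is large enough for \eqref{stab} to hold. Write $\xi-f_k=\sum_{j\ge0}(f_{2^{j+1}k}-f_{2^jk})$. Lemma \ref{meas} and \eqref{stab} give
\begin{equation}\label{app1}
\|W_\la^\xi-W_\la^{f_k}\|_2\le Ck^{-1}\la^{1/2},\qquad \|W_\la^\xi\|_2\le C\la^{1/2}.
\end{equation}
Fix $k$ and $p\in(2,q)$. By Lemma \ref{basic}(a) and H\"older's inequality, the part of $f_k$ outside a large compact subset of $(0,\infty)^{2k}$ is small in $L^p$, uniformly in $N$. By Lemma \ref{dens}, the remaining part can be approximated in $L^p$ by a smooth compactly supported function, uniformly in large $N$. We apply Lemma \ref{meas} once more. For every $\eta>0$ we obtain a Lipschitz local function $f$ such that
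\begin{equation}\label{app2}
\|W_\la^\xi-W_\la^f\|_2\le\eta\,\la^{1/2}\qquad\text{for all large $N$ and all }\la\le N .
\end{equation}
In particular $|v_N^\xi(\la)^{1/2}-v_N^f(\la)^{1/2}|\le\eta$ and $|\varphi^\xi(t)-\varphi^f(t)|\le\eta|t|$.

\medskip
\noindent\emph{Proof of Theorem \ref{thvar}.} The bound on $\sigma_N^2=v_N^\xi(N)$ is contained in \eqref{app1}. The limit \eqref{varas} follows from \eqref{lipv} and \eqref{app2}.

Suppose that the gas converges. For Lipschitz $f$ and fixed $\la$, the numbers $v_N^f(\la)$ converge as $N\to\infty$, because the gaps converge in law and have bounded moments. By \eqref{lipv}, $v_N^f(N)$ is a Cauchy sequence. By \eqref{app2}, so is $\sigma_N^2$.

The lower bound is Lemma \ref{lower}. Finally, let $\xi_0=f^{(0)}$ be local of range $k$, and put $h:=\sum_{|i|\le k}f^{(i)}$. This is a function of $Y_0^{2k}$, locally integrable by Lemma \ref{dens}. For large $N$, the difference $W_{N,N}-h$ does not involve $x_0$. If $\xi$ is not non-degenerate, then $\partial_0h=0$ on $(0,\infty)^{4k}$. By stationarity, every distributional derivative $\partial_iW_{N,N}$ vanishes on the open simplex. The simplex is connected, so $W_{N,N}$ is almost surely constant. \qed

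\medskip
\noindent\emph{Proof of Theorem \ref{thclt}.} By \eqref{lipc} and \eqref{app2}, for each $t$,
\begin{equation}\label{cf}
\lim_{\la\to\infty}\ \sup_{N\ge\la}\big|\varphi^\xi(t)-e^{-v_N^\xi(\la)t^2/2}\big|=0 .
\end{equation}
By Theorem \ref{thvar}, $v_N^\xi(\la)$ is bounded away from zero and infinity for large $\la$. Along any sequence of pairs $(\la,N)$ with $\la\to\infty$ we may pass to a subsequence on which $v_N^\xi(\la)$ converges. L\'evy's continuity theorem then gives \eqref{clt}.

Now let $\xi$ be regularly stabilizing. Use \eqref{app1} and Lemma \ref{lip} for $f_k$, with $k:=\lceil\la^\nu\rceil$. Choose $\nu>0$ so small that $k\le\la^{1/2}$ and $\max(1,L(f_k))^3\la^{-\alpha/4}\le C\la^{-\nu}$ for large $\la$. Then
$$|v_N^\xi(\la)-\sigma_N^2|\le C\la^{-\nu},\qquad \big|\varphi^\xi(t)-e^{-v_N^\xi(\la)t^2/2}\big|\le C|t|(1+t^2)\la^{-\nu}.$$
Esseen's smoothing inequality bounds the distance in \eqref{clt} by $C(T^3\la^{-\nu}+T^{-1})$ for every $T\ge1$. Take $T=\la^{\nu/4}$. \qed

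\medskip
\noindent\emph{Proof of Theorem \ref{thinf}.} Lemmas \ref{decouple} and \ref{lip} hold uniformly in $N$. They therefore pass to $N=\infty$ for Lipschitz functions of finitely many gaps, with $v_N^f(N)$ replaced by its limit. Lemma \ref{meas} passes to the limit for bounded continuous $f$, and then by density for all $f\in L^p$. The bounds of Lemma \ref{basic}(a) and the upper bound of Lemma \ref{dens} also pass to the limit. Hence \eqref{app1}, \eqref{app2} and \eqref{cf} hold for $N=\infty$, and the first assertion follows as above.

For the second assertion we represent $\cP_\infty$ by \eqref{palm}. Its points in $[0,\la]$ have labels $1,\dots,M$ for some random $M$. Put $n:=\lfloor\la\rfloor$.

The score $\xi_0=g_0$ has deterministic total $N$. So \eqref{lipv} gives $\Var(x_m-x_0)\le Cm^{1-\alpha/4}$ for all $m\ge1$. By Chebyshev's inequality, $|M-n|\le\la^{1/2-\alpha/16}$ with probability tending to one. On this event the sum in the theorem differs from $\sum_{i\le n}\xi_i$ by at most the sum of $|\xi_i|$ over $|i-n|\le\la^{1/2-\alpha/16}$. That sum is $o(\la^{1/2})$ in probability. Both statements hold under $\PP$, and therefore under $g_0\,d\PP$.

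It remains to show that $n^{-1/2}W_n^\xi$ has the same limit under $g_0\,d\PP$ as under $\PP$. By \eqref{app2} we may replace $\xi$ by a Lipschitz local function $f$. Put $m:=\lceil n^{1/4}\rceil$ and
$$G:=\exp\Big(\mathrm itn^{-1/2}\sum_{i=10m}^n\big(f^{(i)}-\E f^{(i)}\big)\Big).$$
The omitted terms are negligible. Lemma \ref{decouple}, with $S=g_0$ and with $m$ in place of $n$, gives $\E[g_0G]-\E G=O(m^{-\alpha})$. Together with \eqref{cf} and \eqref{varas}, this completes the proof. \qed

\end{document}
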